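\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{A dispersing billiard flow without a measure of maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finite horizon dispersing billiards on the three-torus whose flow has no measure of maximal entropy. Any finite horizon table becomes such an example after adding finitely many ellipsoids inside an arbitrarily small ball. The topological entropy is finite and is approached by ergodic probabilities with infinite Lyapunov exponent, but every sequence of invariant probabilities that approaches it collapses onto a grazing periodic orbit.
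\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Sinai \cite{Si}, the motion of a particle among convex obstacles on a torus has been a basic model of chaos with singularities. The singularities of these dispersing billiards are the grazing collisions. A ray that cuts into an obstacle by a depth $\varepsilon$ is deflected by an angle of order $\sqrt\varepsilon$. So the derivative blows up like a power of the distance to the singular set, as it does for an expanding Lorenz map.

Pedreira and Pinheiro \cite{PP} showed that, for Lorenz maps, measures of large entropy can feel this blow-up. When the singularity is periodic there are uncountably many ergodic probabilities with infinite Lyapunov exponent, which they call \emph{super-expanding}, and their entropies come arbitrarily close to the topological entropy. They suggested that billiards might behave in the same way. Infinite exponents had been found earlier for interval maps by Dobbs \cite{Do}, and for billiards with infinite horizon by Chernov and Troubetzkoy \cite{CT}. Climenhaga, Demers, Lima and Zhang \cite{CDLZ} have since constructed measures with positive entropy and fast recurrence to the singularities in planar billiards with finite horizon. Krzywo\'n \cite{Kr} has studied when the measure of maximal entropy of a Markov interval map has fast recurrence.

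Behind these results lies the question of how much of the entropy the singularities can capture. Every $C^\infty$ flow on a compact manifold has a measure of maximal entropy \cite{Ne}, whereas diffeomorphisms of finite smoothness may have none \cite{Mi,Bu}. Planar billiards with finite horizon behave like the $C^\infty$ systems. Baladi and Demers \cite{BD} proved that the collision map has a unique measure of maximal entropy under a condition of sparse recurrence to the singularities, and Climenhaga and Day \cite{CD} recently removed that condition. For the flow, uniqueness was proved under a related condition in \cite{BCD}; see \cite{DL} for a survey. Existence for the planar flow is regarded as a consequence of continuity and hyperbolicity \cite[\S1.1]{BD}. In every dimension the flow is continuous, expands convex wave fronts uniformly, and has finite topological entropy \cite{BFK}.

We show that in dimension three the singularities can nevertheless capture all of the entropy. In our examples super-expanding measures approach the topological entropy, as in \cite{PP}, but no invariant probability attains it.

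The closest earlier work is that of B\'alint and T\'oth \cite{BT}. They discovered that, in dimension three, exponentially many itineraries can occur arbitrarily close to a periodic orbit with several grazing collisions. We use this phenomenon, and we make it asymmetric in time. Near our periodic orbit $\gamma$, a trajectory moving away from $\gamma$ has $2N$ choices at each turn, and a trajectory moving towards $\gamma$ has at most three. To make $n$ turns with $2N$ choices, a trajectory must first come exponentially close to $\gamma$. By the square root law this takes at least about $\log n$ turns with few choices, and along one special trajectory about $\log n$ turns are enough. So long excursions near $\gamma$ lose no entropy on the exponential scale, but they pay a large negative power of $n$. The resulting renewal series converges at its critical exponent. This is the situation of a transient Markov shift \cite{Gu}, in which the entropy is not attained.

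\section{Statement of main results}

A {\bf\em dispersing table} is a set $Q=\TT^3\setminus\bigcup_i\operatorname{int}B_i$, where the {\bf\em scatterers} $B_i$ are finitely many disjoint convex bodies with smooth boundaries and positive definite second fundamental forms. It has {\bf\em finite horizon} if every straight line meets the interior of a scatterer. The free flights are then bounded.\footnote{Such tables exist. Take a fine periodic triangulation whose vertices are in general position. A segment contained in the $2$-skeleton can change face only at a vertex and contains at most two vertices, so it is short. Now replace each simplex by a slightly smaller smooth, positively curved body.}

A {\bf\em trajectory} is a unit speed path $q:\RR\to Q$ that is straight away from $\partial Q$ and obeys the law of reflection on $\partial Q$. Every contact with $\partial Q$ counts as a collision. It is {\bf\em grazing} if the angle $\varphi$ between the outgoing velocity and the normal is $\pi/2$. With the topology of locally uniform convergence, the trajectories form a compact metrizable space, which is the usual phase space. The {\bf\em billiard flow} $\Phi$ shifts time and is continuous. By the variational principle, $\htop(\Phi)=\sup h_\mu(\Phi)$, where $\mu$ ranges over all invariant probabilities. A {\bf\em measure of maximal entropy} is one that attains the supremum.

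\begin{maintheorem}\label{A}
Let $Q_0$ be any dispersing table in $\TT^3$ with finite horizon, and let $O$ be an open ball in $Q_0$. One can add finitely many ellipsoids inside $O$ so as to obtain a dispersing table $Q$ whose billiard flow $\Phi$ has the following properties.
\begin{enumerate}
\item[(i)] $0<\htop(\Phi)<\infty$, and $\Phi$ has no measure of maximal entropy.
\item[(ii)] There is a periodic trajectory $\gamma$ with grazing collisions such that, whenever $h_{\mu_k}(\Phi)\to\htop(\Phi)$, every accumulation point of $(\mu_k)$ is carried by $\gamma$ and its time reversal $\bar\gamma$.
\end{enumerate}
\end{maintheorem}

An ergodic probability is {\bf\em super-expanding} if almost every trajectory has no grazing collision and satisfies $\lim_{t\to\infty}\frac1t\log\|D\Phi^t\|=+\infty$. The next result is the counterpart of Theorem~A of \cite{PP}.

\begin{maintheorem}\label{B}
For the table of Theorem~\ref{A} and every $h<\htop(\Phi)$, there are uncountably many super-expanding probabilities with entropy greater than $h$. There is also a compact invariant set without grazing collisions whose entropy is greater than $h$.
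\end{maintheorem}

\begin{maincorollary}\label{C}
For this table, $\mu\mapsto h_\mu(\Phi)$ is not upper semicontinuous, and $\Phi$ is not topologically conjugate to any $C^\infty$ flow on a compact manifold.
\end{maincorollary}

\begin{Remark}\rm
The examples have exact tangencies, so they are not generic. We make no claim about their collision maps or about dimensions greater than three. The constants below are not optimized.
\end{Remark}

\section{Construction of the table}\label{S3}

Let $(x,y,z)$ be the coordinates of $\RR^3$, and put $a=z+y$, $b=z-y$ and $\Pi=\{z=0\}$. Fix $L=180$ and an integer $N$ so large that
\[
h_0:=\frac{\log(2N)}{L}>4 ,
\]
and put $\eta=1/(4N)$. The other parameters are chosen in this order, each in terms of the preceding ones: $\sigma,\rho,\delta$ small, then $R,S$ large. Unless we say otherwise, the constants $C,c>0$ and those implicit in $O(\cdot)$ and $\asymp$ depend only on $N$ and $\sigma$. In $O(\sigma)$ they depend only on $N$.

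\subsection{The cluster}

For $1\le i\le N$ put
\[
x_i=\frac{i-1}{N-1},\qquad s(x)=\sigma(3x-x^2),\qquad s_i=s(x_i),\qquad \ell_i=a-s_ib .
\]
Note that $s_1<\dots<s_N$. The {\bf\em tooth} $T_i$ is the ellipsoid
\[
\frac{(x-x_i)^2}{\eta^2}+\frac{1+s_i}2(y+1)^2+\frac{1-s_i}2(z+1)^2\le1 ,
\]
or equivalently
\begin{equation}\label{tooth}
\frac{(x-x_i)^2}{\eta^2}+\ell_i+\frac{1+s_i}2\,y^2+\frac{1-s_i}2\,z^2\le0 .
\end{equation}
It lies in $\{\ell_i\le0\}$ and does not meet $\{y>0,\ z\ge0\}$. The two {\bf\em guards} are
\[
\frac{(x-x_G)^2}{\eta^2}+\frac{y^2}{R^2}+(z+1)^2\le1,\qquad x_G\in\{-1,2\},
\]
where $R\ge2$. They lie in $\{z\le0\}$. As an auxiliary case we allow $R=\infty$, when they are cylinders. Teeth and guards are called {\bf\em plates}, and $\{-1\le x\le2\}$ is the {\bf\em slab}.

Consider the equilateral triangle with vertices
\[
v_1=(-10,0,0),\qquad v_2=(50,0,0),\qquad v_3=(20,30\sqrt3,0),
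\]
and let $\nu_i$ be the unit vector from $v_i$ towards its centre. The {\bf\em mirror} $M_i$ is the ball of radius $\rho$ centred at $v_i-\rho\nu_i\in\Pi$. The plates and the mirrors are disjoint, and together they form the {\bf\em cluster}. The path $v_1\to v_2\to v_3\to v_1$ is a trajectory $\gamma$ of period $L$. Its side $[v_1,v_2]$, the {\bf\em beam}, grazes every plate.

At a collision the velocity changes by a nonnegative multiple of the outward normal. The signs of the normals give two facts about trajectories of the cluster in $\RR^3$.
\begin{enumerate}
\item[(C1)] $\max(z,0)$ is a convex function of time.
\item[(C2)] On time intervals without mirror collisions, $|z+1|$ and $\dist(y,[-1,0])$ are convex functions of time.
\end{enumerate}

\subsection{Trajectories near $\gamma$}

Along each side of the triangle we use transversal coordinates $(y,z)$, where $y$ is the horizontal distance to the left of the side. On the beam these are the original coordinates. The {\bf\em slope} of a trajectory is the transversal component of its velocity. For a point $v_i+d$ we call $d$ the {\bf\em displacement}. Its transversal component $\zeta$, relative to the side arriving at $v_i$, is the {\bf\em offset}. A {\bf\em crossing} is a passage from $M_1$ to $M_2$ near the beam, and its {\bf\em letter} is the set of indices of the teeth that it touches.

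\begin{Lemma}\label{formal}
Let $w\subset\{1,\dots,N\}$, and let $d,d'\in\RR^3$ be small. Near the beam there is a unique broken line from $v_1+d$ to $v_2+d'$ with one vertex on $\partial T_i$ for each $i\in w$, at which the unit velocities $u^\pm$ and the outward normal $\nu$ satisfy
\[
u^+-u^-=\lambda_i\nu\quad(\lambda_i\in\RR),\qquad (u^++u^-)\cdot\nu=0 .
\]
It depends smoothly on $(d,d')$.
\end{Lemma}

\begin{proof}
The $x$-component of the first equation follows from the other equations, since $|u^\pm|=1$. So each vertex gives four equations in four unknowns, counting the condition that it lie on $\partial T_i$. Linearize them at the beam. We find a continuous piecewise affine map $\xi:[-10,50]\to\RR^2$ with prescribed end values such that, for $i\in w$, $\ell_i(\xi(x_i))=0$ and $\xi'$ jumps at $x_i$ by a multiple of $\nabla\ell_i$. This linear problem has a unique solution, namely the minimizer of $\int|\xi'|^2$ under the constraints. The linearization of $(u^++u^-)\cdot\nu=0$ then determines the $x$-coordinate of the vertex, by \eqref{tooth}. The implicit function theorem applies.
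\end{proof}

We call this broken line a {\bf\em formal crossing}. Its {\bf\em margins} are the numbers $\lambda_i$ for $i\in w$, the values of $\ell_i$ at $x=x_i\pm\eta$ for $i\notin w$, and the values of $z$ at $x=x_G\pm\eta$. They are smooth functions of $(d,d')$ that vanish at $(0,0)$. A true crossing that avoids the guards is a formal one. Conversely, a formal crossing with positive margins is a true one without grazing collisions. Put
\[
\cA=\{\emptyset\}\cup\big\{\{i\}:1\le i\le N\big\}\cup\big\{\{i,i+1\}:1\le i<N\big\},\qquad
\cC=\{(y,z):|y|\le0.9\,z\}.
\]
The alphabet $\cA$ has $2N$ letters.

\begin{Lemma}\label{linear}
Let $w\in\cA$. In the linearized problem, let $d=0$ and let $d'$ have offset $\zeta\in\cC$. Then all margins are at least $c|\zeta|$. The initial slope is $\zeta/60$ if $w=\emptyset$, and $\frac{b(\zeta)}{120}(-1,1)+O(\sigma|\zeta|)$ otherwise.
\end{Lemma}

\begin{proof}
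On $\cC$ the functions $a,b,z$ are at least $|\zeta|/20$. This settles the case $w=\emptyset$. Let $w\ne\emptyset$. When $\sigma=0$ the coordinates decouple: $b$ is affine, while $a$ vanishes up to the last vertex and is affine after it. The solution depends smoothly on $\sigma$. This gives the formula for the slope and the positivity of the last $\lambda_i$, of the margins at the guards, and of the margins after the last vertex.

Let $i=\min w$. Up to $x_i$ we have $a=s_ib$, so $\ell_k=(s_i-s_k)b>0$ for $k<i$. If $w=\{i,i+1\}$, the straight continuation would have $\ell_{i+1}=(s_i-s_{i+1})b<0$ at $x_{i+1}$, where $\ell_{i+1}$ must vanish. Hence $\lambda_i>0$.
\end{proof}

The law of reflection at the point $v_i+d$ of $M_i$ says that
\begin{equation}\label{mirror}
d=\rho\Big(\frac{u^+-u^-}{|u^+-u^-|}-\nu_i\Big).
\end{equation}
The angle of incidence of $\gamma$ is $\pi/6$. So for small slopes $p^\pm$ before and after the collision, we have $|\zeta|\le|d|\le2|\zeta|$ and
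\begin{equation}\label{mirror2}
\zeta=\frac\rho2\,Ep^++O\big(\rho|p^-|+\rho|p^+|^2\big),\qquad E(y,z)=\Big(-\frac{\sqrt3}2\,y,\ \frac2{\sqrt3}\,z\Big).
\end{equation}
The same holds along $\bar\gamma$. Suppose that consecutive mirror collisions, with displacements $d_j$, are joined by segments or formal crossings. Then \eqref{mirror} takes the form
\begin{equation}\label{F}
d_j=\rho F_j(d_{j-1},d_j,d_{j+1}),\qquad F_j(0)=0,\qquad \|F_j\|_{C^2}\le C .
\end{equation}
In particular, for small $\rho$,
\begin{equation}\label{max}
|d_j|\le C\rho\max(|d_{j-1}|,|d_{j+1}|)\le\tfrac12\max(|d_{j-1}|,|d_{j+1}|).
\end{equation}

Let $U_0$ be the set of paths that are within distance less than $\delta$, on $[-L,L]$, of some time shift of $\gamma$ or of $\bar\gamma$. We say that a trajectory is in $U_0$ at time $t$ if its shift by $t$ is in $U_0$. By compactness, along trajectories in $\overline{U_0}$ the slopes and the changes of velocity at the plates tend to zero with $\delta$, uniformly in $R$. The next lemma is the asymmetry in time.

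\begin{Lemma}\label{letters}
Consider a passage between $M_1$ and $M_2$ of a trajectory in $U_0$. Suppose that it lies in $\{z>0\}$ and that its initial displacement is $O(\rho|p|)$, where $p$ is its initial slope. If it starts at $M_1$, its letter belongs to $\cA$. If it starts at $M_2$, its letter is $\emptyset$, $\{N\}$ or $\{N-1,N\}$.
\end{Lemma}

\begin{proof}
Since $z>0$, no guard is hit and $p_z\ge-C\rho|p|$. Hence $\max(a(p),b(p))=p_z+|p_y|\ge|p|/2$. If $a(p)\ge|p|/2$, no tooth is hit. So assume $b(p)\ge|p|/2$, and regard the passage as a graph over the $x$-axis.

At a tooth, the derivative of $a$ jumps by some $\lambda\ge0$, and that of $b$ jumps by $O(\sigma)\lambda$. Let $T_k$ be the last tooth hit. The function $\ell_k$ is convex along the passage, its initial value and derivative are $O(|p|)$, and it is nonpositive at the last hit. Each earlier hit takes place at distance at least $\eta$ from the last. So the earlier jumps add up to at most $C_N|p|$, with $C_N$ depending only on $N$. For small $\sigma$ and $\rho$ it follows that, between the first and the last hit,
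\[
|y|+|z|=O(|p|),\qquad b\ge|p|,\qquad |b'|\le b/5 .
\]
Here we used that both mirrors are at distance at least $9$ from the teeth.

Let $g=a-s(x)b$. Its derivative jumps upwards at each hit before the last, and on the straight pieces
\[
g''=2\sigma b-2\sigma(3-2x)b'\ge c|p| .
\]
At the first and the last hit, \eqref{tooth} gives $\ell_i\le0$ and $|x-x_i|\le C|p|^{1/2}$, so $g\le C|p|^{3/2}$. Suppose some tooth $T_j$ lies strictly between these two. Then convexity gives $g(x_j)\le C|p|^{3/2}-c|p|$. But the trajectory does not enter $T_j$, so $g(x_j)\ge-C|p|^2$ by \eqref{tooth}. This is a contradiction for small $\delta$. Hence the letter belongs to $\cA$.

Finally, let the passage start at $M_2$ and miss $T_N$. Before the first hit, $a/b=a(p)/b(p)+O(\rho)$ along the teeth. At $x=x_N$ we have $a/b\ge s_N-O(|p|)$. So $a/b>s_{N-1}$ along all the teeth, and none is hit.
\end{proof}

\begin{Lemma}\label{below}
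If $\delta$ is small, then for every $R\in[2,\infty]$ a trajectory of the cluster that stays in $\overline{U_0}$ with $z\le0$ for a time $4L$ is $\gamma$ or $\bar\gamma$. So is a trajectory that stays in $\overline{U_0}$ forever.
\end{Lemma}

\begin{proof}
In this proof constants may depend on $\rho$, but not on $R$. By time reversal we may assume that the trajectory follows $\gamma$. Take the stretch from the beginning of one crossing to the end of the second crossing after it. Let $A$ be the largest deviation from $\gamma$ on this stretch, in position and slope.

In each crossing the guards force $z\ge-y^2\ge-A^2$ at $x=-1$ and at $x=2$. Along the crossing, $z$ is convex by (C2) and nonpositive. Hence $z$ and $\dot z$ are $O(A^2)$ there. By \eqref{mirror} the same then holds on the whole stretch. At each collision with a plate the normal has $z$-component at least $1/2$. So the plates change the velocity by only $O(A^2)$.

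Up to errors $O(A^2)$, the horizontal motion therefore follows the linearization at $\gamma$ of the planar billiard with three discs. Its return matrix is $(-1)^3$ times a matrix of determinant one with positive entries. Let $y_1,y_2,y_3$ be the values of $y$ at $x=0$ in the three crossings. Then
\[
y_1+\tau y_2+y_3=O(A^2)\qquad\text{for some constant }\tau>2 .
\]
The tooth $T_1$ forces $y_k\ge-CA^2$, so every $y_k$ is $O(A^2)$. Two consecutive values of $y$ determine a solution of the linearized equation. Hence $A\le CA^2$, and $A=0$.

For the last assertion, $\max(z,0)$ is convex and bounded, hence constant. The constant is zero, because a mirror collision at positive height changes $\dot z$.
\end{proof}

The square root law provides one very fast way of approaching $\gamma$.

\begin{Lemma}\label{cascade}
There is a trajectory $q^*$ of the cluster, the same for all $R$, that arrives from infinity along a ray $r_1$, hits $M_1$, and then follows $\gamma$ forever, with letter $\{N\}$ at every crossing. Let $A_k$ be the norm of the displacement at the start of its $k$-th crossing. Then
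\[
A_1=\rho/100,\qquad A_{k+1}\asymp\rho^3A_k^2 .
\]
The margins of the $k$-th crossing are at least $cA_k^2$. At the three mirror collisions that follow it, $cA_{k+1}\le z\le|d|\le C\rho A_k^2$.
\end{Lemma}

\begin{proof}
We construct the time reversal. Put $\kappa=(3/4)^3$. Consider a ray that leaves $M_2$ along the beam with displacement $O(\rho|p|)$ and small slope $p$, whose direction is within $1/100$ of that of $(-1,\kappa)$. It passes the first guard at height $\asymp|p|$. Since $-\ell_N(p)\asymp|p|$, by \eqref{tooth} it hits $T_N$ at a point with $x-1\asymp|p|^{1/2}$. There its slope changes by a vector of norm $\asymp|p|^{1/2}$ and direction close to that of $(1,1)$. It clears the other plates with margins $\asymp|p|^{1/2}$. If $|p|^{1/2}$ is small enough compared with $\rho$, it reaches $M_1$ with a displacement of norm $A\asymp|p|^{1/2}$ and an offset whose direction is close to that of $(1,1)$.

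Suppose $A\le\rho^4$. By \eqref{mirror2} the ray is reflected by $M_1,M_3,M_2$, with heights and displacements comparable to $A$, $A/\rho$ and $A/\rho^2$ respectively. It leaves $M_2$ with a slope of norm $\asymp A/\rho^3$ and direction close to that of $E^{-3}(1,1)$, which is the direction of $(-1,\kappa)$. So the process repeats.

Given $k$, let the initial slope grow continuously from zero until the $k$-th value of $A$ equals $\rho/100$. The earlier values remain $O(\rho^5)$, so the estimates apply throughout. After the last reflection the ray lies in $\{z>0\}$. Its direction is within $1/10$ of that of $v_3-v_1$, and it rises at a rate bounded below independently of $\rho$. It therefore misses the mirrors and the guards. It misses the teeth because $y>0$ where it crosses the slab. Now let $k\to\infty$ along a subsequence. All the two-sided estimates pass to the limit.
\end{proof}

\subsection{The table}

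Put $\nu^\circ=\nu_2\cos\frac1{100}+(0,0,1)\sin\frac1{100}$ and $d^\circ=\rho(\nu^\circ-\nu_2)$. The offset of $d^\circ$ has norm $\asymp\rho$ and lies in $\{|y|\le0.8z\}$. Let $r_2$ be the reflection of the ray that hits $M_2$ at $v_2+d^\circ$ with velocity $(1,0,0)$. Like $r_1$, it meets no other body of the cluster. The rays $r_1$ and $r_2$ make an angle close to $\pi/3$.

Let $3r$ be the radius of $O$. Dilate $Q_0$ by the factor $S$, and place the cluster at the centre of the dilated ball. For $i=1,2$ add a ball $X_i$ of radius $rS/10$, centred on $r_i$ at distance $rS$ from its origin. For large $S$ this is a dispersing table with finite horizon. Contracting it by the factor $S$ gives the table $Q$ of Theorem~\ref{A}. This only rescales time, so from now on we work with the dilated table. We shall prove that its topological entropy is $h_0$.

\section{An upper bound for the entropy}\label{S4}

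The {\bf\em word} of a piece of trajectory is the list of the bodies that it hits. In this section constants may depend on all the parameters already fixed, but not on $S$. A {\bf\em run} is a bounded maximal time interval during which a trajectory of the cluster is in $U_0$.

\begin{Lemma}\label{runs}
Let $\tau(\omega)$ be the infimum of the durations of the runs with word $\omega$. For each finite $R$,
\[
\sum_\omega e^{-h_0\tau(\omega)}<\infty .
\]
\end{Lemma}

\begin{proof}
By time reversal it suffices to treat runs near $\gamma$. Cut a run into turns, each starting at $M_1$. By (C1) and Lemma~\ref{below}, the times with $z\le0$ form an interval of length at most $4L$. On each of the remaining intervals, of which there are at most two, no guard is hit and \eqref{max} holds. So on each of them $|d_j|$ first decreases and then increases, by a factor at least $2$ at every step except near the minimum. Thus, apart from a bounded number of exceptional turns, the run consists of at most two \emph{incoming} stretches, where $|d_j|$ decreases, and at most two \emph{outgoing} stretches, where it increases. Let $m$ and $n$ be the total numbers of incoming and outgoing turns. Since $\sum|d_j|\le C$, the run lasts at least $(m+n)L-C$.

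If $|d_{j-1}|\le|d_j|$, the slope before the $j$-th collision is at most a multiple of $|d_j|$, with a constant independent of $\rho$. Then \eqref{mirror2} gives $|d_j|\asymp\rho|p_j^+|$, again with constants independent of $\rho$. So Lemma~\ref{letters} applies to the outgoing turns, and to the time reversals of the incoming turns. An outgoing turn has at most $2N$ possible letters. An incoming turn has at most three, each with at most two teeth. Hence there are at most $C(m+1)(n+1)3^m(2N)^n$ words with given $m$ and $n$.

We claim that $n\le C4^m$. Let $e^{-D}$ be the deviation from $\gamma$, in position and slope, at the start of a turn. At a mirror a deviation is multiplied by at most a constant. At a plate a deviation $A$ becomes at most $C\sqrt A$, because the plate contains a ball of fixed radius tangent at the collision point, and $\gamma$ does not enter that ball. Apply this backwards in time. An incoming turn changes $D$ to at most $4D+C$, and an exceptional turn changes it to at most $CD$. An outgoing stretch of $k$ turns lowers $D$ by at least $k-C$. At the first turn $D\le C$, since the run is maximal. So $0\le D\le C4^m$ throughout, and the claim follows.

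As $e^{h_0L}=2N$, the sum is at most
\[
C\sum_{m\ge0}\ \sum_{n\le C4^m}(m+1)(n+1)\Big(\frac3{2N}\Big)^m\le C\sum_{m\ge0}(m+1)\Big(\frac{48}{2N}\Big)^m<\infty.\qedhere
\]
\end{proof}

The guards are there to keep all other long trajectories away from the many teeth. Call $T_2,\dots,T_{N-1}$ the {\bf\em inner teeth}.

\begin{Lemma}\label{three}
One can choose $R<\infty$ and $t_*$ with the following property. Suppose that a trajectory of the cluster hits mirrors at times $t_0$ and $t_1$. Then, throughout $[t_0+t_*,t_1-t_*]$, it stays in $U_0$, or it hits no inner tooth, or it hits no mirror.
\end{Lemma}

\begin{proof}
By (C2), during $[t_0,t_1]$ the trajectory lies in the box $\cB=[-60,60]^2\times[-1,1]$. Indeed, if it went below $z=-1$ between two mirror collisions, the convex function $|z+1|$ would be positive between two of its zeros.

Let $K$ be the compact set of complete trajectories of the cluster with $R=\infty$ that lie in $\cB$. For these, $\max(z,0)$ is constant by (C1). If the constant were positive, no collision could change the velocity, and the trajectory would be unbounded. So $z\le0$ on $K$.

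Suppose that a trajectory in $K$ meets one of the planes $x=-1$, $x=2$. The guard forces $z=0$ there. On the surrounding interval without mirror collisions, $z$ is convex and has an interior maximum, so it vanishes identically. The normals of the plates at points of $\Pi$ have positive $z$-component, so the velocity is constant on this interval. Thus this piece is a segment in $\Pi$ joining $M_1$ to $M_2$ or to $M_3$. In the second case it meets no tooth. In the first case $T_1$ and $T_N$ force $y\ge0$ at $x=0$ and at $x=1$. The inner teeth meet $\Pi$ inside $\{0<x<1,\ y\le0\}$. So if the segment touches one of them, it is the beam, and the trajectory is $\gamma$ or $\bar\gamma$.

Let $K_0$ consist of the shifts of $\gamma$ and $\bar\gamma$, let $K_2$ consist of the trajectories in $K$ contained in the slab, and put $K_1=K\setminus(K_0\cup K_2)$. By Lemma~\ref{below}, $K_0$ is open and closed in $K$. By the preceding paragraph, a trajectory in $K_2$ lies in the interior of the slab, while any other trajectory in $K$ leaves the slab within a bounded time. So $K_2$ is open and closed too. Trajectories in $K_1$ do not touch the inner teeth, and those in $K_2$ do not touch the mirrors. Decreasing $\delta$, we may assume that $\overline{U_0}$ is disjoint from $K_1\cup K_2$.

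In the space of paths, choose open neighbourhoods $U_1\supset K_1$ and $U_2\supset K_2$ so that $U_0,U_1,U_2$ are disjoint, $q(0)$ is not on an inner tooth for $q\in U_1$, and $q(0)$ is not on a mirror for $q\in U_2$. A limit of trajectories as $R\to\infty$ is a trajectory for $R=\infty$. So, for large $R$ and $t_*$, every trajectory with $q([-t_*,t_*])\subset\cB$ belongs to $U_0\cup U_1\cup U_2$. The lemma follows by connectedness.
\end{proof}

Fix this $R$. Two simple counts complete the picture.

\begin{Lemma}\label{counts}
Consider pieces of trajectories of the cluster that begin and end at collisions. Let $\tau(\omega)$ be the infimum of the durations of those with word $\omega$. Then $\sum e^{-4\tau(\omega)}$ converges when taken over the words without inner teeth, and also when taken over the words without mirrors. A bounded complete trajectory that hits no mirror alternates between two plates.
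\end{Lemma}

\begin{proof}
The seven bodies other than the inner teeth are at mutual distances at least $1/2$. There are at most $7\cdot6^k$ words in them with $k$ flights, and $6e^{-2}<1$.

On a bounded complete trajectory that hits no mirror, both functions in (C2) are constant. If one of them were positive, no collision could change the velocity. So $z=-1$ and $y\in[-1,0]$. Near this set every plate blocks the passage, so the trajectory alternates between two adjacent plates. By compactness, any piece without mirror collisions also does so, except during a bounded time at each end. Hence the number of words without mirrors and with $\tau(\omega)\le t$ is $O(t+1)$.
\end{proof}

A {\bf\em visit} is a finite maximal sequence of consecutive collisions of a lifted trajectory of the table with one copy of the cluster. Extended by two rays, it is a trajectory of the cluster in $\RR^3$. Let $U$ be the set of trajectories of the table that have a lift in $U_0$, and put
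\[
\phi=4+(h_0-4)\mathbf 1_U .
\]
For the word $\omega$ of a visit, let $c(\omega)$ be the infimum of $\int\phi\,dt$, from the first to the last collision, over all visits with that word.

\begin{Lemma}\label{visits}
There is $W<\infty$, independent of $S$, such that $\sum_\omega e^{-c(\omega)}\le W$.
\end{Lemma}

\begin{proof}
Cut a visit at its first and last mirror collisions, if it has any, and apply Lemma~\ref{three} to the middle piece. In the first alternative of that lemma, the run containing $[t_0+t_*,t_1-t_*]$ is contained in $[t_0,t_1]$. So every visit is cut into a bounded number of pieces. Each of them has bounded duration, or has no mirrors, or has no inner teeth, or is a run. There are finitely many words of bounded duration. The other three series converge by Lemmas~\ref{counts} and~\ref{runs}. The sum is bounded by a constant times a finite product of these series.
\end{proof}

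\begin{Proposition}\label{upper}
If $S$ is large, every invariant probability $\mu$ satisfies
\[
h_\mu(\Phi)\le4+(h_0-4)\,\mu(U).
\]
\end{Proposition}

\begin{proof}
By ergodic decomposition we may assume that $\mu$ is ergodic. A trajectory is determined by its itinerary (Lemma~\ref{itinerary}). So entropy can be computed from words, using Abramov's formula.

Suppose first that almost every trajectory stays with one copy of the cluster forever. If it hits no mirror, it alternates between two plates and the entropy is zero. Otherwise it hits mirrors at arbitrarily large positive and negative times, and Lemma~\ref{three} applies. Either it stays in $U_0$, and is $\gamma$ or $\bar\gamma$ by Lemma~\ref{below}, or it avoids the inner teeth. In the last case $h_\mu(\Phi)\le2\log6<4$.

In the remaining case, almost every trajectory is a bi-infinite sequence of \emph{stages}. A stage is a visit, or a collision with a scatterer outside the cluster, followed by the flight to the next stage. That flight has length between $cS$ and $CS$. Give each stage a symbol that records the word of the visit, if there is one, and the two ends of the flight up to lattice translation. Here a copy of the cluster counts as a single end. The number of possible pairs of ends is at most $C$.

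For a symbol $\omega$, let $\tilde c(\omega)$ be the infimum of $\int\phi\,dt$ over the stages with that symbol. By Lemma~\ref{visits}, for large $S$,
\[
\sum_\omega e^{-\tilde c(\omega)}\le C(1+W)\,e^{-4cS}\le1 .
\]
Let $\hat\mu$ be the probability induced on the section formed by the beginnings of stages, and let $\bar t$ be the mean return time. The symbols generate. By Jensen's inequality, the entropy of their distribution is at most $\int\tilde c\,d\hat\mu$. Therefore
\[
h_\mu(\Phi)\le\frac1{\bar t}\int\tilde c\,d\hat\mu\le\int\phi\,d\mu.\qedhere
\]
\end{proof}

\section{Measures with large entropy and infinite Lyapunov exponent}\label{S5}

We now construct trajectories that spend most of their time making free choices in $\cA$. Such a trajectory leaves $X_1$, approaches $\gamma$ along $q^*$, moves away with prescribed letters, and exits to $X_2$. To follow $q^*$ closely enough, it must arrive at $X_1$ along the time reversal of a piece of the same kind and of comparable depth. We solve the reflection equations by a contraction, as in the anti-integrable limit for small scatterers \cite{Ch}, and then check that the margins are positive. Constants again depend only on $N$ and $\sigma$, unless we say otherwise.

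Given a large $m$, define $n=n(m)$ by $\rho^{2n+2}<A_m\le\rho^{2n}$. By Lemma~\ref{cascade}, $n$ is comparable to $2^m$, with constants depending on $\rho$. Let $w=(w_1,\dots,w_n)\in\cA^n$ with $w_1=\{N\}$. The {\bf\em half-block} $H(w)$ is the following word. It starts at $M_1$ and follows $\gamma$. Its first $m-1$ crossings have letter $\{N\}$, and its next $n$ crossings have letters $w_1,\dots,w_n$. It stops at $M_2$, at the end of the last crossing. Number its mirror collisions so that the crossing with letter $w_1$ goes from collision $0$ to collision $1$. The last one is then $J=3n-2$.

Consider the linearization of \eqref{F} for $1\le j<J$, with $d_0=0$ and $d_J=d^\circ$. Eliminating the unknowns from the left, we find that its solution satisfies $\hat d_j=\hat G_j\hat d_{j+1}$, where $\hat G_j=\rho\,\partial_3F_j(0)+O(\rho^2)$. The vector $\hat G_jd$ depends only on the offset of $d$, so we also regard $\hat G_j$ as a map on offsets. By \eqref{mirror2}, its leading term is $\frac\rho2E$ composed with the map that takes the final offset of a flight to its initial slope. By Lemma~\ref{linear}, and because $E$ multiplies $|y|/z$ by $3/4$,
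\begin{equation}\label{cone}
\hat G_j\cC\subset\{|y|\le0.8z\},\qquad|\hat G_j\zeta|\asymp\rho|\zeta|\quad\text{for }\zeta\in\cC .
\end{equation}
Let $\hat\zeta_j$ be the offset of $\hat d_j$, and put $\alpha(w)=|\hat\zeta_1|$. For small $\rho$ and large $m$,
\begin{equation}\label{alpha}
\rho^{3.5n}\le\alpha(w)\le\rho^{2.5n}.
\end{equation}
In particular, $A_m^2/\alpha(w)$ and $\alpha(w)/A_m$ tend to zero as $m\to\infty$, uniformly in $w$.

A {\bf\em block of order $m$} is a word
\[
\overline{H(w')}\ X_1\ H(w)\ X_2,\qquad\text{where }\ \tfrac12\le\alpha(w')/\alpha(w)\le2
\]
and the bar denotes reversal.

\begin{Proposition}\label{blocks}
There is $m_0$ such that every bi-infinite concatenation of blocks of orders at least $m_0$ is the itinerary of a trajectory without grazing collisions. A block of order $m$ lasts $2n(m)L+O(m)$, with a constant depending on the table. In a crossing with letter $w_k$, $k\ge2$, every collision with a tooth has $\log(1/\cos\varphi)\ge n-k$.
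\end{Proposition}

\begin{proof}
Choose a point on each mirror that occurs in the itinerary. Join consecutive points by a segment, a formal crossing, or the shortest path through $X_1$ or $X_2$, as the itinerary prescribes. The directions at the ends of these paths are $C$-Lipschitz functions of the points. So the right-hand side of \eqref{mirror} defines a contraction, with constant $C\rho$, of the product of the spheres with the supremum metric. Let $(d_j)$ be its fixed point. The resulting broken line obeys the law of reflection at the mirrors and at $X_1$ and $X_2$. Since the directions vary by only $O(\rho)$, we have $d_J=d^\circ+O(\rho^2)$ in every half-block.

Fix a block and put $\alpha=\alpha(w)$. Its \emph{centre} consists of the mirror collisions with index $j\le0$ in both halves. The equations there are those of the trajectory that runs through $q^*$ backwards, hits $X_1$ perpendicularly, and runs through $q^*$ forwards. Denote the displacements of that trajectory by $d_j^*$, and put
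\[
\theta=A_m^2+\max_{\text{centre}}|d_j-d_j^*| .
\]

\begin{Claim}\label{c1}
We have $\theta\le C\rho\alpha$. In both halves, $\zeta_j\in\cC$ and $|\zeta_j|\asymp|\hat\zeta_j|$ for $1\le j\le J$.
\end{Claim}

\begin{proof}[Proof of the claim]
In the centre, each difference $|d_j-d_j^*|$ is at most $C\rho$ times the larger of the two neighbouring differences. Also $|d_1^*|,|d_2^*|\le C\rho A_m^2$. Hence
\begin{equation}\label{theta}
\theta\le CA_m^2+C\rho\max|d_1|,
\end{equation}
where the maximum is over the two halves.

Now consider either half. Since $\rho F_1(d_0^*,d_1^*,d_2^*)=d_1^*$, we have $F_1(d_0,0,0)=O(\theta)$. By the mean value theorem, equations \eqref{F} for $1\le j<J$ can be written as
\[
d_j=\rho\,(B_j^-d_{j-1}+B_j^0d_j+B_j^+d_{j+1}),
\]
with the term $B_1^-d_0$ replaced by $F_1(d_0,0,0)$. The matrices differ from those of the linearized equations by $O(|d_{j-1}|+|d_j|+|d_{j+1}|)$. Moreover $\sum_{j=0}^J|d_j|=O(\rho)$ by \eqref{max}. Eliminating from the left gives $d_j=G_jd_{j+1}+O((C\rho)^j\theta)$, with $\sum_j\|G_j-\hat G_j\|\le C\rho^2$. Therefore
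\[
\zeta_j=\hat G_j\zeta_{j+1}+O\big(\rho\beta_j|\zeta_{j+1}|+(C\rho)^j\theta\big),\qquad\sum_j\beta_j\le C\rho .
\]

Let $\|v\|_j$ be the least $t\ge0$ such that $t\hat\zeta_j+v$ and $t\hat\zeta_j-v$ both belong to $\cC$. By \eqref{cone},
\[
\|v\|_j\asymp|v|/|\hat\zeta_j|,\qquad\|\hat G_jv\|_j\le\|v\|_{j+1},\qquad|\hat\zeta_j|\ge\alpha/2 .
\]
So $e_j=\|\zeta_j-\hat\zeta_j\|_j$ satisfies $e_J\le C\rho$ and
\[
e_j\le e_{j+1}+C\beta_j(1+e_{j+1})+C(C\rho)^j\theta/\alpha .
\]
It follows that $e_j\le C\rho(1+\theta/\alpha)$ for all $j$. In particular $|d_1|\le C\alpha+C\rho\theta$ in both halves. With \eqref{theta} and \eqref{alpha}, this gives $\theta\le C\rho\alpha$ for large $m$. Hence $e_j\le C\rho$, and the claim follows.
\end{proof}

\begin{Claim}
All the formal crossings have positive margins, and the other flights meet no scatterer in their interior.
\end{Claim}

\begin{proof}[Proof of the claim]
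Along $q^*$, the margins of the first $m-1$ crossings and the heights of the collisions in the centre are at least $cA_m$. In the block they differ from these by $O(\theta)=o(A_m)$, so they are positive.

Consider the crossing with letter $w_k$, $k\ge2$. By Claim~\ref{c1} and \eqref{cone}, its final offset $\zeta$ lies in $\cC$ and its initial displacement is $O(\rho|\zeta|)$. By Lemma~\ref{linear}, its margins are at least
\[
c|\zeta|-C\rho|\zeta|-C|\zeta|^2>0 .
\]

Compare the crossing with letter $w_1=\{N\}$ with the $m$-th crossing of $q^*$. Their initial points differ by $O(\theta)$, and their final points differ by $d_1+O(A_m^2)$. By Lemma~\ref{linear}, each margin exceeds the corresponding positive margin of $q^*$ by at least
\[
c\alpha-C\theta-CA_m\alpha>0 .
\]

All mirror collisions have positive height. So the segments from $M_2$ to $M_3$ and from $M_3$ to $M_1$ miss the guards. They miss the teeth because $y>0$ wherever they meet the slab. Finally, the flights to $X_1$ and $X_2$ lie in $\{z>0\}$, with directions within $O(\rho)$ of those of $r_1$ and $r_2$. They miss the other scatterers for the same reasons as those rays do.
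\end{proof}

So the broken line is a trajectory without grazing collisions. A flight between two mirrors has length $60+O(|d_j|+|d_{j+1}|)$, and the displacements in a half-block have bounded sum. This gives the duration. In the crossing with letter $w_k$, $k\ge2$, both end displacements are at most $C\rho(C\rho)^{3(n-k)}$. By Lemma~\ref{formal}, a bound of the same form holds for $\lambda_i=2\cos\varphi$.
\end{proof}

\subsection{Proof of Theorems~\ref{A} and~\ref{B} and Corollary~\ref{C}}

\begin{proof}[Proof of Theorem~\ref{B}]
By Proposition~\ref{upper}, $\htop(\Phi)\le h_0$. There are $(2N)^{n-1}$ admissible words $w$ of length $n=n(m)$. By \eqref{alpha}, their amplitudes $\alpha(w)$ fall into $O(n)$ dyadic intervals, with a constant depending on $\rho$. So there is a set $\mathcal W_m$ of at least $c(2N)^n/n$ words whose amplitudes differ by a factor at most $2$. Any two of them form a block.

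By Proposition~\ref{blocks} and Lemma~\ref{itinerary}, the concatenations of these $|\mathcal W_m|^2$ blocks define a compact invariant set without grazing collisions. Its return map to $X_2$ is conjugate to the full shift on the blocks. By Abramov's formula, the uniform Bernoulli measure gives an invariant probability of entropy at least
\[
\frac{2\log|\mathcal W_m|}{2nL+O(m)}\longrightarrow\frac{\log(2N)}L=h_0\qquad(m\to\infty).
\]
Hence $\htop(\Phi)=h_0$, and the second assertion is proved.

For the first assertion we follow the idea of \cite{PP}, and use a distribution of lengths with finite mean and infinite second moment. For $k>m$, let $\mathsf B_k$ be the block of order $k$ in which all letters are $\{N\}$. For $0<\varepsilon<1$, distribute the mass $1-\varepsilon$ uniformly on the blocks above, and give $\mathsf B_k$ the mass $3\varepsilon\,4^{m-k}$. The block $\mathsf B_k$ lasts $O(2^k)$, so the mean duration is finite. The Bernoulli measure therefore defines an ergodic probability $\mu_\varepsilon$ for the flow, without grazing collisions. These probabilities are distinct. As $\varepsilon\to0$, their entropy tends to that of the measure above.

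By Proposition~\ref{blocks}, the sum of $\log(1/\cos\varphi)$ over $\mathsf B_k$ is at least $c\,4^k$, where now $c$ depends on the table. This sum has infinite mean. By Birkhoff's theorem,
\[
\frac1t\sum_{\text{collisions in }[0,t]}\log\frac1{\cos\varphi}\longrightarrow\infty\qquad\mu_\varepsilon\text{-almost everywhere}.
\]
Consider a flat wave front. Its curvature operator $\mathcal K$ remains positive semidefinite, and just after a collision it has an eigenvalue at least $c/\cos\varphi$; see \cite{BCST}. During the next flight, of length $\tau$, the area of the front is multiplied by
\[
\det(I+\tau\mathcal K)\ge\max(1,c/\cos\varphi).
\]
The product of these factors up to time $t$ is at most $\|D\Phi^t\|^2$. So $\mu_\varepsilon$ is super-expanding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We have seen that $\htop(\Phi)=h_0$ for the dilated table. Suppose $h_{\mu_k}(\Phi)\to h_0$. By Proposition~\ref{upper}, $\mu_k(U)\to1$. So every accumulation point is an invariant probability supported in $\overline U$. By Lemma~\ref{below}, it is carried by $\gamma$ and $\bar\gamma$. This proves (ii). Applied to a constant sequence, (ii) shows that a measure of maximal entropy would be carried by two periodic orbits. Its entropy would then be zero, a contradiction. This proves (i).
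\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
By Theorem~\ref{A}, there are measures with entropy tending to $\htop(\Phi)>0$ that converge to a measure of zero entropy. By Newhouse's theorem \cite{Ne}, the time-one map of a $C^\infty$ flow on a compact manifold has a measure of maximal entropy. Averaging it over a unit of time gives one for the flow.
\end{proof}

\section{Appendix}

The following fact is well known; compare \cite{St}. We include a proof because grazing collisions must be allowed.

\begin{Lemma}\label{itinerary}
In the lift to $\RR^3$ of a dispersing table with finite horizon, two trajectories with the same bi-infinite sequence of scatterers coincide up to a shift of time.
\end{Lemma}

\begin{proof}
Let $q_j,q_j'$ be the collision points and $u_j,u_j'$ the outgoing velocities. Let $\tau_j,\tau_j'$ be the lengths of the following flights. Write $u_j-u_{j-1}=\lambda_j\nu_j$, where $\nu_j$ is the outward normal and $\lambda_j\ge0$, and similarly for the second trajectory. The sequence $I_j=(q_j-q_j')\cdot(u_j-u_j')$ is bounded, and
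\[
I_{j+1}-I_j=\frac{\tau_j+\tau_j'}2\,|u_j-u_j'|^2+(q_{j+1}-q_{j+1}')\cdot(\lambda_{j+1}\nu_{j+1}-\lambda_{j+1}'\nu_{j+1}') .
\]
The last term is nonnegative by convexity. The flights are bounded below, so $\sum|u_j-u_j'|^2<\infty$. Hence $I_j\to0$ in both directions, and the nondecreasing sequence $I_j$ vanishes identically. Thus $u_j=u_j'$ for all $j$. By strict convexity, $q_j=q_j'$ whenever $\lambda_j>0$, and this happens for some $j$ because the horizon is finite.
\end{proof}

\end{document}
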